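\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Fb}{\overline{\F}_p}
\newcommand{\bs}{\backslash}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
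\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{kor}[thrm]{Corollary}
\theoremstyle{remark}
\newtheorem{bmrk}[thrm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Large torsion primes]{Large primes in the cohomology of hyperbolic manifolds of finite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the primes that divide the torsion in the cohomology of a fixed odd-dimensional hyperbolic manifold of finite volume as the weight $m$ of the coefficients grows. For almost all $m$ we find a torsion prime $p$ with $p/m\to\infty$. Over every imaginary quadratic field in which $2$ splits, this yields mod $p$ Galois representations, for infinitely many $p$, which have large image, are unramified outside $p$ and a fixed finite set, and have no pure lift that is semistable at $p$.
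\end{abstract}

\maketitle

\section{Introduction}

Let $G=\Spin(d,1)$ with $d=2n+1\ge3$, let $\Gamma\subset G$ be a torsion free lattice, and put $X=\Gamma\bs\bH^d$. If $X$ is not compact, we assume that
\begin{equation}\label{a1}
\Gamma\cap P=\Gamma\cap N_P
\end{equation}
for every $\Gamma$-cuspidal parabolic subgroup $P$, where $N_P$ is the unipotent radical. Fix $\tau_1\ge\dots\ge\tau_{n+1}\ge0$, all in $\Z$ or all in $\frac12+\Z$. For $m\ge1$ let $\tau(m)$ be the irreducible representation of $G$ of highest weight $(\tau_1+m,\dots,\tau_{n+1}+m)$. M\"uller and Pfaff \cite{MP} defined the analytic torsion $T_X(\tau(m))$. For integral weights they showed that its logarithm is asymptotic to a nonzero multiple of $\vol(X)\,m\dim\tau(m)$.

Through Cheeger--M\"uller theorems, formulas of this kind imply that the torsion in the cohomology of arithmetic groups grows exponentially with the weight. This was carried out in \cite{MaM,MP2} for compact quotients and in \cite{PR,MR2} for quotients with cusps. The corresponding results for growing level begin with Bergeron and Venkatesh \cite{BV}. A main reason for the interest in this torsion is that it gives rise to Galois representations \cite{Sc}, which should usually not come from characteristic zero. However, the order of a group says nothing about its prime divisors. As far as the growth theorems go, nearly all the torsion could be $2$-primary. Large primes and classes which do not lift have long been observed in computations, starting with those of Grunewald (see \cite{Se,CD}), but we know of no theorem which produces them on a fixed manifold for almost all weights.

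The purpose of this paper is to prove such a theorem. We first describe the coefficients. Let $\bG$ be the split group $\Spin_{d+1}$ over $\Z$, so that $G\subset\bG(\C)$. By rigidity \cite{GR}, after a conjugation in $\bG(\C)$ we have $\Gamma\subset\bG(R)$, where $R=\cO_F[1/N_0]$ for a number field $F\subset\C$ and an integer $N_0$. Choose any $\bG$-stable $\Z$-lattice in $\tau(m)$ and let $V(m)$ be its base change to $R$. Let $W\ne0$ be a free $\Z$-module of finite rank on which $\Gamma$ acts through a finite quotient. We call $W$ \emph{cuspidal} if $W^{\Gamma\cap P}=0$ for all $\Gamma$-cuspidal $P$. For compact $X$ this is no condition, and one may take $W=\Z$. Cuspidal modules exist for every $\Gamma$ (Remark \ref{exist}). We fix one and put
\[
L(m):=V(m)\otimes_\Z W .
\]
The group $H^*(\Gamma,L(m))$ is finite. Let $\cP(m)$ be the set of primes dividing its order. Our first result is the following.

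\begin{thrm}\label{theo1}
For all $A,\delta>0$ there is $B_0$ such that for every $B\ge B_0$ and every set $\cM\subset\{1,\dots,B\}$ with $\#\cM\ge\delta B$ one has
\[
\#\bigcup_{m\in\cM}\cP(m)\ \ge\ A\,\frac{B}{\log B}.
\]
In particular, there is a set of integers $m$ of density one along which $\cP(m)\neq\emptyset$ and
\begin{equation}\label{erdos}
\frac{\max\cP(m)}{m}\longrightarrow\infty .
\end{equation}
\end{thrm}

The group $\Gamma$ is not assumed to be arithmetic. The statement \eqref{erdos} is an analogue of Stewart's theorem \cite{St} that the largest prime factor of $2^m-1$, divided by $m$, tends to infinity on a set of density one.

Next we turn to Galois representations. Let $F$ be imaginary quadratic, with ring of integers $\cO$ and discriminant $d_F$. Put $V_{k,k'}=\Sym^k\cO^2\otimes\overline{\Sym^{k'}\cO^2}$. For a compact open subgroup $U\subset\GL_2(\A_{F,f})$ let
\[
Y_U=\GL_2(F)\bs\bigl(\bH^3\times\GL_2(\A_{F,f})\bigr)/U .
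\]
Scholze \cite{Sc} attaches a semisimple representation $\bar r\colon\Gal(\overline F/F)\to\GL_2(\Fb)$ to every Hecke eigenclass in $H^*(Y_U,V_{k,k'}\otimes\Fb)$. For odd $p$ and any continuous two-dimensional $\bar r$ we define the sign
\[
\varepsilon(\bar r):=\prod_{w\mid p}\det\bar r\bigl(\Art_w(-1)\bigr)\in\{\pm1\},
\]
where $\Art_w$ is the local reciprocity map.

\begin{thrm}\label{theo2}
Let $F$ be an imaginary quadratic field in which $2$ splits. There is a level $U$, depending only on $F$, with the following property. Fix $k'\ge0$. For every $k\not\equiv k'\bmod 2$ outside a set of density zero there are a prime $p=p(k)$, with $p(k)/k\to\infty$, and a Hecke eigenclass in $H^1(Y_U,V_{k,k'}\otimes\Fb)$ whose Galois representation $\bar r$ satisfies:
\begin{enumerate}
\item $\bar r$ is unramified outside $2p\,d_F$;
\item the image of $\bar r$ contains a conjugate of $\SL_2(\F_p)$;
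\item $\varepsilon(\bar r)=-1$.
\end{enumerate}
\end{thrm}

The sign is an obstruction to lifting. We call a $p$-adic representation \emph{pure} if, for some $\mathsf w\in\Z$, at almost all places $w$ it is unramified and its Frobenius eigenvalues are algebraic with all complex absolute values equal to $(Nw)^{\mathsf w/2}$.

\begin{kor}\label{kor1}
Let $F$ be as in Theorem \ref{theo2}. For infinitely many primes $p$ there is a representation $\bar r\colon\Gal(\overline F/F)\to\GL_2(\Fb)$, unramified outside $2p\,d_F$ and with image containing $\SL_2(\F_p)$, such that no twist of $\bar r$
\begin{enumerate}
\item lifts to a pure representation over $\overline\Q_p$ which is semistable above $p$, or
\item arises from a cohomological cusp form on $\GL_2(\A_F)$ of any weight and any level prime to $p$, or
\item extends to $\Gal(\overline\Q/\Q)$.
\end{enumerate}
\end{kor}

For example, over $\Q(\sqrt{-7})$ we obtain such representations unramified outside $14p$ for infinitely many $p$. Condition (2) of Theorem \ref{theo2} matters here, because reducible or dihedral representations of sign $-1$ can be obtained from class field theory. We make no assertion about lifts which are not semistable at $p$. Also, the primes seen in computations are far larger than \eqref{erdos} guarantees.

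We now sketch the method. The Reidemeister torsion of $L(m)$ is a number $t(m)\in F^\times$ whose prime factors lie above $N_0$ or above $\cP(m)$. The trace formula of \cite{MP} and the Cheeger--M\"uller theorem of M\"uller and Rochon \cite{MR1} give an exact formula
\begin{equation}\label{exact0}
\log|t(m)|=\text{polynomial in }m\ +\ \sum_\ell b_\ell(m).
\end{equation}
Here $\ell$ runs over the lengths of the closed geodesics, and $b_\ell$ is a linear recurrence sequence whose characteristic roots are algebraic of modulus $e^{-\ell}$. In dimension three, formulas of this type go back to \cite{Mu2,MFP}. The growth theorems use the polynomial and treat the sum as an error. We do the opposite. An integral difference operator removes the polynomial and the short geodesics. This produces many products of powers of the $t(m)$ which have polynomial height and whose absolute values are exponentially close to $1$, but different from $1$. A counting argument, in the spirit of Nesterenko's criterion for linear independence \cite{Ne}, shows that they generate a group of large rank. Hence they involve many primes.

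For Theorem \ref{theo2} we take for $W$ a supercuspidal type at $2$. Forcing a large image by a local condition is a familiar device (see \cite{KW}). It requires local-global compatibility at $2$ for a torsion class which is not yet known to be non-Eisenstein. We derive the case we need by the method of \cite{Sc} and \cite[\S3]{ACC}, and claim no novelty for that step. Local-global compatibility away from $p$ for torsion classes is studied in general by Hevesi \cite{He}.

Section \ref{secprel} contains notation and the arithmetic properties of $t(m)$. In sections \ref{sectr} and \ref{sectors} we prove \eqref{exact0} and show that infinitely many of its terms are nonzero. Section \ref{secind} contains the Diophantine argument, and section \ref{secgal} treats Galois representations. The main results are deduced in section \ref{secproof}.

\section{Preliminaries}\label{secprel}

\subsection{}
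We use the notation of \cite{MP}, with the numbering of its arXiv version. Thus $G=NAK$, the group $M=\Spin(2n)$ is the centralizer of $A$ in $K$, and $w_0$ is the nontrivial element of the restricted Weyl group. For $j=0,\dots,n$ put
\begin{equation}\label{lambda}
\lambda_{m,j}:=m+\tau_{j+1}+n-j,
\end{equation}
and let $\sigma_{m,j}\in\hat M$ have highest weight
\begin{equation}\label{sigma}
(m+\tau_1+1,\dots,m+\tau_j+1,\ m+\tau_{j+2},\dots,m+\tau_{n+1}).
\end{equation}
Then $\sigma_{m,j}\ne w_0\sigma_{m,j}$. The Plancherel polynomial $P_\sigma$ is even of degree $2n$.

A nontrivial semisimple $\gamma\in\Gamma$ is conjugate to some $m_\gamma a_\gamma\in MA$. Let $\ell(\gamma)$ be the length of its closed geodesic, let $n_\Gamma(\gamma)$ be the index of $\langle\gamma\rangle$ in its centralizer, and put
\[
L_{\rm sym}(\gamma,\sigma)=\frac{\overline{\tr\sigma(m_\gamma)}+\overline{\tr w_0\sigma(m_\gamma)}}{\det\left(\Id-\Ad(m_\gamma a_\gamma)|_{\bar{\mathfrak n}}\right)}\,e^{-n\ell(\gamma)}.
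\]
By \cite[\S10]{MP} we have
\begin{equation}\label{count}
\#\{[\gamma]\colon\ell(\gamma)\le u\}=O(e^{2nu}),\qquad |L_{\rm sym}(\gamma,\sigma)|\le C\dim(\sigma)e^{-n\ell(\gamma)}.
\end{equation}

\subsection{}
Let $\Phi$ be the image of $\Gamma$ in $\GL(W)$. For a subgroup $H\subset\Phi$ let $\Gamma_H\subset\Gamma$ be its inverse image, and put $X_H=\Gamma_H\bs\bH^d$. Each $\Gamma_H$ satisfies \eqref{a1}. Write $X'$ for the covering with $H=1$. The character $\chi_W$ of $W$ is rational valued. By Artin's induction theorem there are $a_H\in\Q$ with
\begin{equation}\label{artin}
\chi_W=\sum_Ha_H\Ind_H^\Phi1 .
\end{equation}
Let $\kappa(X_H)$ be the number of cusps. It is the sum, over the cusps $P$ of $X$, of the dimensions of the $\Gamma\cap P$-invariants in $\Ind_H^\Phi1$. Since $W$ is cuspidal, we get
\begin{equation}\label{cancel}
\sum_Ha_H\vol(X_H)=\rk(W)\vol(X),\qquad\sum_Ha_H\kappa(X_H)=0 .
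\end{equation}

\begin{bmrk}\label{exist}
The logarithms of the elements of $\Gamma\cap N_P$ span the complexified Lie algebra of $N_P$. So, modulo a prime of $R$ of degree one and large norm $p$, each group $\Gamma\cap P$ maps onto the unipotent radical of a proper parabolic subgroup of $\bG(\F_p)$. A cuspidal representation of this finite group, realized over a number field and then regarded as a $\Q$-vector space, therefore contains a cuspidal $W$.
\end{bmrk}

\subsection{}
Let $\overline X_H$ be the Borel--Serre compactification and $Z_H$ its boundary, which is a union of $2n$-tori. Let $E_m$ be the flat bundle attached to $\tau(m)$. Since $\tau_{n+1}+m>0$, the restriction map $H^*(\overline X_H,E_m)\to H^*(Z_H,E_m)$ is injective \cite[\S\S1, 5]{MR1}. For compact $X$ this says that the cohomology vanishes.

\begin{lem}\label{acyclic}
The group $H^*(\Gamma,L(m))$ is finite.
\end{lem}

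\begin{proof}
Apply the injectivity to $X'$, tensor with $W$ and take $\Phi$-invariants. This shows that $H^*(\Gamma,L(m)\otimes_R\C)$ injects into $\bigoplus_PH^*(\Gamma\cap P,L(m)\otimes_R\C)$. The group $\Gamma\cap P\cong\Z^{2n}$ acts unipotently on $\tau(m)$ and by nontrivial characters on $W\otimes\C$. Hence the last groups vanish. So $H^*(\Gamma,L(m))$ is a finitely generated torsion $R$-module.
\end{proof}

Fix a triangulation of $\overline X$. Let $t(m)\in F^\times$ be the Reidemeister torsion of the acyclic complex $C^*(\overline X,L(m)\otimes_RF)$, taken with respect to the cells and a basis of $L(m)$. It is well defined up to a sign, which we choose arbitrarily. Since $\chi(\overline X)=0$, any $F$-basis of $L(m)\otimes_RF$ gives the same value. Of the two conventions $t(m)^{\pm1}$ we take the one for which $|t(m)|$ is the torsion of \cite{Mu1,MR1}. Let $h$ be the absolute logarithmic Weil height.

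\begin{lem}\label{height}
\begin{enumerate}
\item If $\fp$ is a prime of $R$ at which $t(m)$ is not a unit, then $\fp$ lies above a prime in $\cP(m)$.
\item There is $C_0$ such that $h(t(m))\le m^{C_0}$ for all $m\ge2$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\fp$ does not lie above $\cP(m)$, the cochain complex is acyclic over the local ring $R_\fp$. Its torsion then lies in $R_\fp^\times$. This proves (1).

The coboundary maps are given by fixed matrices over $\Z[\Gamma]$, which involve finitely many $\gamma\in\Gamma$. Let $V_0$ be the sum of the fundamental representations of $\bG$, with a fixed $\Z$-basis. Then $\tau(m)$ is the subrepresentation of some $V_0^{\otimes r}$, $r=O(m)$, generated by a tensor product of highest weight vectors. It has a basis whose members are obtained from this vector by applying $O(m)$ Chevalley generators. Their coordinates are integers of size $\exp(O(m\log m))$. The images of the basis vectors under our finitely many $\gamma$ have coordinates in $N_0^{-O(m)}\cO_F$, and all conjugates of these coordinates are of size $\exp(O(m\log m))$.

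Now $\dim\tau(m)=m^{O(1)}$. By Cramer's rule the entries of the coboundary matrices in this basis have a common denominator of size $\exp(m^{O(1)})$, and their conjugates obey the same bound. Hence all minors have height $m^{O(1)}$. As $t(m)$ is an alternating product of at most $d$ minors, (2) follows.
\end{proof}

\section{The trace formula}\label{sectr}

For $\nu\in\hat K$ let $A_\nu$ be the operator induced by minus the Casimir element on sections of the locally homogeneous bundle attached to $\nu$. Its regularized heat trace on $X_H$ is the constant term, as $Y\to\infty$, of the integral of the pointwise trace of the heat kernel over the part $X_H(Y)$ of height at most $Y$ \cite[\S5]{MP}. On every $X_H$ we use the height function pulled back from $X$.

Let $\sigma\in\hat M$ with $\sigma\ne w_0\sigma$. There are unique integers $m_\nu(\sigma)$, almost all zero, with $\sigma+w_0\sigma=\sum_\nu m_\nu(\sigma)\nu|_M$. With the Casimir constant $c(\sigma)$ of \cite[\S4]{MP}, put
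\[
\theta_H(t,\sigma):=e^{-tc(\sigma)}\sum_\nu m_\nu(\sigma)\Tr_{\rm reg}\bigl(e^{-tA_\nu}\text{ on }X_H\bigr).
\]
The trace formula \cite[Theorem 6.1]{MP}, applied to the virtual heat kernel of \cite[\S8]{MP}, states that
\begin{equation}\label{trH}
\begin{split}
\theta_H(t,\sigma)={}&2\vol(X_H)\int_\R e^{-t\lambda^2}P_\sigma(i\lambda)\,d\lambda
+\sum_{[\gamma]}\frac{\ell(\gamma)}{n_{\Gamma_H}(\gamma)}L_{\rm sym}(\gamma,\sigma)\frac{e^{-\ell(\gamma)^2/4t}}{\sqrt{4\pi t}}\\
&+c_H\dim(\sigma)\,t^{-1/2}+\kappa(X_H)\,j(t,\sigma).
\end{split}
\end{equation}
The sum runs over the nontrivial semisimple classes of $\Gamma_H$. The constant $c_H$ does not depend on $\sigma$. The function $j(t,\sigma)$ comes from the distributions $\mathcal I$ and $J$ of \cite{MP} and does not depend on $H$. A change of the height functions affects only $c_H$, as one sees from the coefficient of $\log Y$ in \cite[\S5]{MP}.

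Put $\theta(t,\sigma):=\sum_Ha_H\theta_H(t,\sigma)$ and
\[
c(\ell,\sigma):=\sum_{\ell(\gamma)=\ell}\frac{\chi_W(\gamma)}{n_\Gamma(\gamma)}L_{\rm sym}(\gamma,\sigma),
\]
where the sum runs over classes of $\Gamma$. The hyperbolic term of $X_H$ is that of $X$ weighted by the character of $\Ind_H^\Phi1$. So \eqref{artin}, \eqref{cancel} and \eqref{trH} give, with a constant $c_W$ independent of $\sigma$,
\begin{equation}\label{trW}
\begin{split}
\theta(t,\sigma)={}&2\rk(W)\vol(X)\int_\R e^{-t\lambda^2}P_\sigma(i\lambda)\,d\lambda+c_W\dim(\sigma)\,t^{-1/2}\\
&+\sum_\ell\ell\,c(\ell,\sigma)\frac{e^{-\ell^2/4t}}{\sqrt{4\pi t}} .
\end{split}
\end{equation}

\begin{lem}\label{discrete}
There are real numbers $\mu_1<\mu_2<\cdots$ tending to infinity and nonzero integers $m_i$ such that $\theta(t,\sigma)=\sum_{i\ge1}m_ie^{-t\mu_i}$. Moreover $\sum_i|m_i|(1+|\mu_i|)^{-e}<\infty$ for large $e$.
\end{lem}

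\begin{proof}
Fix $\nu$, and let $A_{\nu,W}$ be the operator $A_\nu$ on $X$ twisted by the flat unitary bundle $W\otimes\C$. By \eqref{artin}, the combination with coefficients $a_H$ of the integrals over $X_H(Y)$ is the integral over $X(Y)$ of the pointwise trace of the kernel of $e^{-tA_{\nu,W}}$. The terms in $\log Y$ cancel by \eqref{cancel}, so this integral has a finite limit. The limit is the square of the Hilbert--Schmidt norm of $e^{-tA_{\nu,W}/2}$. Hence $A_{\nu,W}$ has discrete spectrum, and the combination of regularized traces equals $\Tr e^{-tA_{\nu,W}}$.

The eigenfunctions lift to $X'$, where the counting function of the eigenvalues has polynomial growth \cite[(5.1)]{MP}. This gives the expansion and the bound. The sum is infinite, because by \eqref{trW} the function $\theta(t,\sigma)$ grows like a nonzero multiple of $t^{-d/2}$ as $t\to0$.
\end{proof}

By \eqref{count} the series
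\[
\mathcal D(z,\sigma):=\sum_\ell\ell\,c(\ell,\sigma)e^{-z\ell}
\]
converges absolutely for $\Re z>n$.

\begin{lem}\label{poles}
The function $\mathcal D(z,\sigma)$ continues holomorphically to the quadrant $\Re z>0$, $\Im z>0$. It does not continue holomorphically to the region $\Re z>-1$, $\Im z>0$.
\end{lem}

\begin{proof}
Let $e$ be a large integer and $z$ a large real number. Multiply \eqref{trW} by $t^ee^{-tz^2}$ and integrate over $(0,\infty)$. Since
\[
\int_0^\infty e^{-tz^2}\frac{e^{-\ell^2/4t}}{\sqrt{4\pi t}}\,dt=\frac{e^{-z\ell}}{2z},
\]
Lemma \ref{discrete} gives
\[
\sum_i\frac{e!\,m_i}{(z^2+\mu_i)^{e+1}}=r(z)+\Bigl(-\frac1{2z}\frac d{dz}\Bigr)^e\,\frac{\mathcal D(z,\sigma)}{2z}
\]
with a Laurent polynomial $r$. The left hand side is meromorphic on $\C$, and its poles are real or purely imaginary. Integrating $e$ times in the quadrant, which is simply connected, we obtain the first claim. The second holds because the left hand side has a pole at $\sqrt{-\mu_i}$ for each $\mu_i>0$.
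\end{proof}

\section{The analytic torsion}\label{sectors}

We recall the Cheeger--M\"uller theorem for manifolds with cusps. The space $H^*(Z_H,E_m)$ carries the $L^2$ inner product on harmonic forms. It splits into two parts according to the sign of the weights of $A$ in Kostant's theorem. Restriction followed by projection maps $H^*(\overline X_H,E_m)$ isomorphically onto one of these parts, and the inverse is given by Eisenstein series. This defines an inner product on $H^*(\overline X_H,E_m)$. Let $\tau_R$ denote Reidemeister torsion with respect to orthonormal bases of cohomology. By \cite[Theorem 1.1]{MR1},
\begin{equation}\label{CM}
\log T_{X_H}(\tau(m))=\log\tau_R(\overline X_H,E_m)-\tfrac12\log\tau_R(Z_H,E_m)-\kappa(X_H)\,c_{\tau(m)},
\end{equation}
where $c_{\tau(m)}$ depends only on the representation. For compact $X$ the last two terms are absent, and \eqref{CM} is \cite[Theorem 1]{Mu1}.

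\begin{lem}\label{CMW}
One has $\sum_Ha_H\log T_{X_H}(\tau(m))=\log|t(m)|$.
\end{lem}

\begin{proof}
Lift the triangulation to $\overline{X'}$ and use the admissible metric of $E_m$ to define an inner product on cochains. The group $\Phi$ acts isometrically on the cochains and on the cohomology of $\overline{X'}$. For a unitary representation $\psi$ of $\Phi$, let $f(\psi)$ be the logarithm of the torsion of $(C^*(\overline{X'},E_m)\otimes\psi)^\Phi$ with respect to the induced inner products on cochains and cohomology. Then $f$ is additive in $\psi$.

For $\psi=\Ind_H^\Phi1$ the complex is that of $H$-invariants, which is the cochain complex of $\overline X_H$. The constructions above commute with pull-back, so the inner products on cochains and on cohomology are those of $\overline X_H$ multiplied by one and the same constant. This does not change the torsion. For $\psi=W\otimes\C$ the complex is acyclic, and $f(\psi)=\log|t(m)|$. Thus \eqref{artin} gives
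\[
\sum_Ha_H\log\tau_R(\overline X_H,E_m)=\log|t(m)| .
\]

In the same way, $\sum_Ha_H\log\tau_R(Z_H,E_m)$ is the logarithm of the torsion of $\partial\overline X$ with coefficients in $E_m\otimes W$. On each boundary torus this flat bundle is an iterated extension of line bundles with nontrivial holonomy of finite order. Each of these has torsion $1$ by the product formula, since the torus has dimension at least two. Finally, the last term of \eqref{CM} drops out by \eqref{cancel}.
\end{proof}

For a length $\ell$ of a closed geodesic put
\begin{equation}\label{bl}
b_\ell(m):=\frac12\sum_{j=0}^n(-1)^{j+1}c(\ell,\sigma_{m,j})\,e^{-\lambda_{m,j}\ell}.
\end{equation}

\begin{prop}\label{exact}
There is a polynomial $b_0$ such that for all $m>n$
\begin{equation}\label{exact1}
\log|t(m)|=b_0(m)+\sum_{\ell>0}b_\ell(m).
\end{equation}
Moreover, there are constants $D$ and $e_0$ such that the following holds.
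\begin{enumerate}
\item For every $\ell$ one has $b_\ell(m)=\sum_{x\in\cX_\ell}a_x(m)x^m$. Here $\cX_\ell$ is a finite set of algebraic numbers of modulus $e^{-\ell}$ and degree at most $e_0$, and the $a_x$ are complex polynomials of degree at most $D$.
\item For every $u\ge0$ there is $\eta>0$ with $\sum_{\ell>u}|b_\ell(m)|=O(e^{-(u+\eta)m})$.
\item For every $m>n$ there are infinitely many $\ell$ with $b_\ell(m)\ne0$.
\end{enumerate}
\end{prop}

\begin{proof}
By \cite[\S7 and Proposition 8.2]{MP},
\[
\log T_{X_H}(\tau(m))=\frac12\frac d{ds}\bigg|_{s=0}\frac1{\Gamma(s)}\int_0^\infty t^{s-1}\sum_{j=0}^n(-1)^{j+1}e^{-t\lambda_{m,j}^2}\,\theta_H(t,\sigma_{m,j})\,dt .
\]
We sum over $H$, use Lemma \ref{CMW} and insert \eqref{trW}. The first term of \eqref{trW} contributes $\rk(W)$ times the logarithm of the $L^2$-torsion, which is a polynomial in $m$ by \cite[Proposition 9.2]{MP}. The second contributes a constant multiple of $\sum_j(-1)^j\dim(\sigma_{m,j})\lambda_{m,j}$, which is also a polynomial. For the third term we use
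\[
\int_0^\infty e^{-t\lambda^2}\,\ell\,\frac{e^{-\ell^2/4t}}{\sqrt{4\pi t}}\,\frac{dt}t=e^{-\lambda\ell}.
\]
Since $\lambda_{m,j}>n$, we may interchange sum and integral by \eqref{count}. This proves \eqref{exact1}.

Let $e^{\pm\ell(\gamma)},e^{\pm i\vartheta_1},\dots,e^{\pm i\vartheta_n}$ be the eigenvalues of $\gamma$ in the vector representation of $\bG$. They lie in an extension of $F$ of degree at most $(d+1)!$. By \eqref{sigma} and Weyl's character formula, $\tr\sigma_{m,j}(m_\gamma)$ and $\tr w_0\sigma_{m,j}(m_\gamma)$ are linear combinations of the sequences $e^{im(\pm\vartheta_1\pm\dots\pm\vartheta_n)}$. If $m_\gamma$ is singular, one differentiates numerator and denominator of Weyl's formula, and the coefficients become polynomials in $m$ of degree at most $n(n-1)$. Together with \eqref{lambda} this gives (1). For $\ell=0$ we take $\cX_0=\{1\}$.

Part (2) follows from \eqref{count}, the discreteness of the length spectrum, and the polynomial growth of $\dim\sigma_{m,j}$.

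Suppose that (3) fails for some $m$. Then
\[
\sum_{j=0}^n(-1)^{j+1}\mathcal D(s+\lambda_{m,j},\sigma_{m,j})=2\sum_{\ell>0}\ell\,b_\ell(m)e^{-s\ell}
\]
is an entire function of $s$. Put $z=s+\lambda_{m,n}$. For $j<n$ we have $\lambda_{m,j}-\lambda_{m,n}\ge1$. So by Lemma \ref{poles} the terms with $j<n$ are holomorphic for $\Re z>-1$, $\Im z>0$. Then the same is true for $\mathcal D(z,\sigma_{m,n})$, which contradicts that lemma.
\end{proof}

\section{Multiplicative independence}\label{secind}

This section uses only the formal properties established so far.

\begin{prop}\label{rank}
Let $F\subset\C$ be a number field. Let $t(m)\in F^\times$ be a sequence such that, for all large $m$,
\[
h(t(m))\le m^{C_0},\qquad\log|t(m)|=\sum_{\ell\in\cL}b_\ell(m).
\]
Here $\cL\subset[0,\infty)$ has only finitely many elements in each bounded interval, and the $b_\ell$ have the properties (1), (2), (3) of Proposition \ref{exact} for large $m$. Let $A,\delta>0$. If $B$ is large enough, then for every $\cM\subset\{1,\dots,B\}$ with $\#\cM\ge\delta B$ the group $\mathcal G\subset F^\times$ generated by the $t(m)$, $m\in\cM$, has rank at least $AB/\log B$.
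\end{prop}

\begin{proof}
\emph{Step 1: removal of roots of unity.}
There is an integer $q$, depending only on $e_0$, such that $x^q=y^q$ whenever $x,y$ have degree at most $e_0$ and $x/y$ is a root of unity. Some residue class $r_0$ modulo $q$ contains at least $\delta B/q$ elements of $\cM$. The sequence $t(qm+r_0)$ again satisfies the hypotheses, with characteristic roots $x^q$ and possibly a larger $C_0$. Since $A$ and $\delta$ are arbitrary, it suffices to treat each of these $q$ sequences. Collecting equal roots and omitting those with coefficient zero, we may thus assume:
\begin{itemize}
\item[(a)] $a_x\ne0$ for all $x\in\cX:=\bigcup_\ell\cX_\ell$;
\item[(b)] the quotient of two distinct Galois conjugates of elements of $\cX$ is never a root of unity.
\end{itemize}
By property (3), the set $\cX$ is infinite.

\emph{Step 2: small linear forms.}
Put
\begin{equation}\label{choiceu}
u:=12(C_0+4)(D+2)A/\delta .
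\end{equation}
Let $\cZ$ be the finite set of all Galois conjugates of the elements of $\bigcup_{\ell\le u}\cX_\ell$. Let $\lambda$ be the smallest $\ell$ with $\cX_\ell\not\subset\cZ$. Then $\lambda>u$. Put $\cX^*=\cX_\lambda\setminus\cZ$, $J=(D+1)\#\cZ$ and $J'=(D+1)\#\cX^*$. For $k\ge1$ let
\[
f_k(T)=\sum_{j=0}^Jf_{k,j}T^j\in\Z[T]
\]
be a nonzero integer multiple of $\prod_{z\in\cZ}(T-z^k)^{D+1}$, and put
\[
y_k(m):=\prod_{j=0}^Jt(m+jk)^{f_{k,j}} .
\]
Consider the operator which sends a sequence $\varphi(m)$ to $\sum_jf_{k,j}\varphi(m+jk)$. It annihilates $a_x(m)x^m$ for $x\in\cZ$. For $x\in\cX^*$ it sends $a_x(m)x^m$ to $a_{x,k}(m)x^m$, where the polynomial $a_{x,k}$ has the same degree as $a_x$, because $f_k(x^k)\neq0$ by (b). Using (2) we obtain
\begin{equation}\label{filter}
\log|y_k(m)|=\sum_{x\in\cX^*}a_{x,k}(m)x^m+O_k\bigl(e^{-(\lambda+\eta)m}\bigr).
\end{equation}

Replace $m$ by $m+ik$ and regard the main term as a function of $i$. It is a linear combination of the $J'$ functions $i\mapsto i^ex^{ki}$, where $x\in\cX^*$ and $0\le e\le D$. By (b) the numbers $x^k$ are distinct, so these functions are linearly independent on $\{0,\dots,J'-1\}$. By (a), the coefficient with $e=\deg a_x$ has absolute value equal to a positive constant times $e^{-\lambda m}$. Hence there are $c_k,C_k>0$ such that for every large $m$ there is $i\in\{0,\dots,J'-1\}$ with
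\begin{equation}\label{twosided}
c_ke^{-\lambda m}\le\bigl|\log|y_k(m+ik)|\bigr|\le C_km^De^{-\lambda m}.
\end{equation}
The element $y_k(m+ik)$ lies in $\mathcal G$ if $\cM$ contains the progression $m,m+k,\dots,m+(J+J'-1)k$.

\emph{Step 3: choice of progressions.}
By Szemer\'edi's theorem \cite{Sz} there is an integer $w$ such that every set of at least $\delta w/4$ out of $w$ consecutive integers contains an arithmetic progression of length $J+J'$. Divide the integers in $[\delta B/4,B]$ into blocks of $w$ consecutive integers, leaving fewer than $w$ over. Call a block \emph{good} if it contains at least $\delta w/4$ elements of $\cM$. The good blocks contain at least $\delta B/2-w$ elements of $\cM$. So for large $B$ there are at least $\delta B/(3w)$ of them. Put
\[
g:=\lceil(D+2)\lambda^{-1}\log B\rceil .
\]
For large $B$ we have $g\ge w$, so an interval of length $g$ contains the initial points of at most $2g/w$ blocks. We can therefore select
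\begin{equation}\label{r}
r\ge\frac{\delta B}{6g}
\end{equation}
good blocks whose initial points $m_1<\dots<m_r$ satisfy $m_{i+1}-m_i\ge g$.

The progressions in these blocks have difference $k\le w$. So Step 2 provides $y_1,\dots,y_r\in\mathcal G$ with
\begin{equation}\label{yi}
h(y_i)\le CB^{C_0},\qquad ce^{-\lambda m_i}\le\bigl|\log|y_i|\bigr|\le CB^De^{-\lambda m_i},
\end{equation}
where $c,C>0$ do not depend on $B$ or $\cM$.

\emph{Step 4: counting.}
Let $n_1,\dots,n_r$ be integers, not all zero, with $|n_j|<B$. Let $i$ be the first index with $n_i\neq0$. Since $e^{-\lambda g}\le B^{-D-2}$, we get from \eqref{yi}, for large $B$,
\[
\Bigl|\sum_jn_j\log|y_j|\Bigr|\ge e^{-\lambda m_i}\Bigl(c-CB^{D+1}\sum_{j\ge1}B^{-(D+2)j}\Bigr)>0 .
\]
Thus the $B^r$ products $\prod_jy_j^{n_j}$ with $0\le n_j<B$ are distinct modulo roots of unity. Their heights are at most $B^{C_0+3}$.

Let $s$ be the rank of $\mathcal G$. The logarithmic embedding identifies $\mathcal G$ modulo torsion with a lattice in a real vector space of dimension $s$. By the product formula, $h$ is the restriction of a multiple of the $\ell^1$-norm. By the theorems of Northcott and Kronecker, every nonzero lattice vector has norm at least some $h_0=h_0(F)>0$. The open balls of radius $h_0/2$ about the lattice points are disjoint, and a comparison of volumes gives
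\[
B^r\le\bigl(1+2B^{C_0+3}/h_0\bigr)^s\le B^{(C_0+4)s}.
\]
For large $B$ we have $g\le2(D+2)\lambda^{-1}\log B$. By \eqref{r} and \eqref{choiceu} it follows that
\[
s\ge\frac r{C_0+4}\ge\frac{\delta\lambda}{12(C_0+4)(D+2)}\cdot\frac B{\log B}\ge A\,\frac B{\log B}.\qedhere
\]
\end{proof}

\section{Galois representations}\label{secgal}

In this section $F$ is imaginary quadratic and $2=v\bar v$ splits in $F$. Then $\cO^\times=\{\pm1\}$, and $d_F\equiv1\bmod8$ is divisible by a prime $q\ge5$. Let
\[
\Gamma:=\ker\bigl(\SL_2(\cO)\to\SL_2(\cO/q\cO)\bigr).
\]
An element of finite order in $\SL_2(\cO)$ has trace in $\{0,\pm1,\pm2\}$, and an element which fixes a cusp has eigenvalues $\pm1$. So $\Gamma$ is torsion free and satisfies \eqref{a1}.

\subsection{}
We choose two irreducible two-dimensional complex representations $\phi_1,\phi_2$ of the Weil group of $\Q_2$, both with finite image.

Let $\phi_1$ be primitive, that is, not induced from a character. Such representations exist \cite{We,BH}. The projective image of $\phi_1$ is $A_4$ or $S_4$. Its restriction to inertia is irreducible, since otherwise it would be induced from the unramified quadratic extension.

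Let $\phi_2$ be induced from a character $\xi$ of the unramified quadratic extension whose restriction to the elements of norm one has order greater than $5$. Those elements are the quotients of units by their conjugates. So some element of inertia acts in $\phi_2$ with eigenvalues whose ratio has order greater than $5$.

Let $\pi_1,\pi_2$ be the corresponding supercuspidal representations of $\GL_2(\Q_2)$. By \cite{Pa} there is an irreducible representation $\omega_i$ of $\GL_2(\Z_2)$ which is a \emph{type} for $\pi_i$: an irreducible smooth representation of $\GL_2(\Q_2)$ contains $\omega_i$ if and only if it is an unramified twist of $\pi_i$. We regard $\omega=\omega_1\otimes\omega_2$ as a representation of
\[
U_2^0:=\GL_2(\cO_v)\times\GL_2(\cO_{\bar v}).
\]
It is trivial on the principal congruence subgroup $U_2$ of some level $2^a$, $a\ge2$. Let $e_\omega$ be its central idempotent in the group algebra of $U_2^0/U_2$. This finite group has order prime to every $p\ge5$.

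Let $U^0$ be the principal congruence subgroup of level $q$ in $\GL_2(\hat\cO)$, and let $U$ be the one of level $2^aq$. Then $\Gamma\bs\bH^3$ is a component of $Y_{U^0}$, and $Y_U\to Y_{U^0}$ is a Galois covering with group $U_2^0/U_2$. Realize the dual of $\omega$ over a number field $E$, and let $W$ be a stable $\cO_E$-lattice in it. We regard $W$ as a $\Z[\Gamma]$-module.

\begin{lem}\label{cusp}
The module $W$ is cuspidal. If $p\ge5$ and $\omega$ is reduced to $\Fb$, then $e_\omega$ annihilates the cohomology with coefficients in $\Fb$ of the Borel--Serre boundary of $Y_{U'}$, for every $U'$ obtained from $U$ by shrinking the level at $p$.
\end{lem}

\begin{proof}
If $\omega_i$ had a nonzero vector fixed by the upper triangular unipotent matrices in $\GL_2(\Z_2)$, it would contain a character of the group of upper triangular matrices. Then it would occur in a principal series representation, which is impossible for a supercuspidal type. The dual of $\omega$ and its reduction modulo $p$ have no such vector either.

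At a level which is maximal at $2$, the fundamental group of a boundary torus is dense in a $U_2^0$-conjugate of the group of upper triangular unipotent matrices in $U_2^0$. This follows from the Iwasawa decomposition and strong approximation for the additive group. Hence it acts on the dual of $\omega$ through nontrivial characters of order a power of $2$. Both claims follow.
\end{proof}

\subsection{}
Let $\widetilde\bG$ be the quasi-split unitary group $\mathrm U(2,2)$ of $F/\Q$. Let $\bP$ be its Siegel parabolic subgroup, with Levi factor $\bM=\operatorname{Res}_{F/\Q}\GL_2$. The place $v$ identifies $\widetilde\bG(\Q_2)$ with $\GL_4(\Q_2)$. It identifies $\bM(\Q_2)$ with the block diagonal subgroup, one of the two factors being embedded by the inverse transpose. Let $\widetilde U$ be the principal congruence subgroup of level $2^aq$ in $\widetilde\bG(\hat\Z)$. Its intersection with $\bM$ is $U$.

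Let $\mathfrak s$ be the union of the Bernstein components of $\GL_4(\Q_2)$ with supercuspidal support $\pi_1'\otimes\pi_2'$, where $\pi_i'\in\{\pi_i,\pi_i^\vee\}$. Let $\tilde e$ be the idempotent in the Hecke algebra of $(\GL_4(\Q_2),\widetilde U_2)$ given by the projector onto $\mathfrak s$ in the Bernstein centre \cite{Be}. It is invariant under $g\mapsto g^{-1}$, because $\mathfrak s$ is stable under passing to contragredients. Only finitely many components have $\widetilde U_2$-fixed vectors. So $\tilde e$ has finitely many conjugates under the automorphisms of $\C$, and its coefficients are algebraic.

Choose an integer $N_1$ which is divisible by $6d_F$, by the discriminant of $E$ and by the orders of the images of $\phi_1$ and $\phi_2$, and such that $\tilde e$ has coefficients in $\Lambda:=\overline\Z[1/N_1]$. Let $p\nmid N_1$. We fix a homomorphism $\Lambda\to\Fb$, by which we reduce $\omega$, $\tilde e$ and $\phi_i$, and an isomorphism $\C\cong\overline\Q_p$ which induces it.

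\begin{lem}\label{induct}
Let $\Pi$ be a smooth representation of $\bM(\Q_2)$ over $\Fb$ with $e_\omega\Pi\ne0$. Then $\tilde e\cdot\Ind_{\bP(\Q_2)}^{\widetilde\bG(\Q_2)}\Pi\ne0$.
\end{lem}

\begin{proof}
Let $\Pi_0$ be the representation of $\bM(\Q_2)$ compactly induced from a $\Lambda$-lattice in $\omega$. Since $\omega$ is a type, $\Pi_0\otimes\C$ lies in the Bernstein component of $\pi_1\otimes\pi_2$. So its parabolic induction lies in $\mathfrak s$. As $\Ind\Pi_0$ embeds into $\Ind(\Pi_0\otimes\C)$, the element $\tilde e$ acts as the identity on $(\Ind\Pi_0)^{\widetilde U_2}$.

By assumption there is a homomorphism $\Pi_0\to\Pi$ whose image $\Pi'$ has nonzero $U_2$-invariants. Parabolic induction is exact, and so is taking invariants under the pro-$2$ group $\widetilde U_2$. Hence $\tilde e$ acts as the identity on $(\Ind\Pi')^{\widetilde U_2}$. This space is nonzero, since every nonzero vector of $(\Pi')^{U_2}$ defines a function in it which is supported on $\bP(\Q_2)\widetilde U_2$.
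\end{proof}

\subsection{}
Let $S$ be the set of primes dividing $2p\,d_F$. Let $\bT$ and $\widetilde\bT$ be the spherical Hecke algebras of $\bM$ and $\widetilde\bG$ outside $S$, and let $\mathcal S\colon\widetilde\bT\to\bT$ be the unnormalized Satake map. Write $\widetilde Y$ for the locally symmetric spaces of $\widetilde\bG$. They are complex manifolds of real dimension $8$. We use three known results.

\smallskip\noindent
(I) Let $\fm\colon\bT\to\Fb$ be a system of eigenvalues occurring in $H^*(Y_U,V_{k,k'}\otimes\Fb)$. There is a continuous semisimple two-dimensional representation $\bar r_\fm$, unramified outside $S$, such that Frobenius at a place $w$ outside $S$ has characteristic polynomial $X^2-\fm(T_w)X+Nw\,\fm(S_w)$. See \cite[Corollary 5.4.3, Remark 5.4.6]{Sc} and \cite[Theorem 2.3.5]{ACC}. The degree four Hecke polynomials of $\fm\circ\mathcal S$ are the characteristic polynomials of Frobenius in the sum of $\bar r_\fm$ and a cyclotomic twist of $(\bar r_\fm^c)^\vee$ \cite[\S2.2]{ACC}. Here $c$ denotes complex conjugation.

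\smallskip\noindent
(II) Give the full Hecke algebra $\Z_p[\widetilde\bG(\A_f^p)/\!/\widetilde U^p]$ the weakest topology for which it acts $p$-adically continuously on all spaces of holomorphic cusp forms of tame level $\widetilde U^p$, arbitrary level at $p$, and sufficiently divisible scalar weight. Then its map to the discrete endomorphism ring of $\varinjlim_{\widetilde U_p}H^i_c(\widetilde Y_{\widetilde U_p\widetilde U^p},\F_p)$ is continuous \cite[Theorem 4.3.1]{Sc}.

\smallskip\noindent
(III) A cohomological cuspidal automorphic representation $\widetilde\Pi$ of $\widetilde\bG(\A)$, unramified outside $S$, has a four-dimensional $p$-adic representation of $\Gal(\overline F/F)$ which matches its Hecke polynomials outside $S$. Since $2$ splits in $F$, the restriction to the Weil group at $v$ corresponds, up to semisimplification and an unramified twist, to $\widetilde\Pi_2$ under the local Langlands correspondence \cite[Theorem 2.3.3]{ACC}.

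\begin{prop}\label{lgc}
Suppose that $\fm$ occurs in $e_\omega H^*(Y_U,V_{k,k'}\otimes\Fb)$. Then the semisimplified restriction of $\bar r_\fm\oplus(\bar r_\fm^c)^\vee$ to the inertia group at $v$ is the reduction of $\phi_1'\oplus\phi_2'$, for some $\phi_i'\in\{\phi_i,\phi_i^\vee\}$.
\end{prop}

\begin{proof}
For each of the spaces below, $\cH^i$ and $\cH^i_c$ denote the direct limits of ordinary and compactly supported cohomology with coefficients in $\Fb$ over all levels at $2$ and $p$. The level at the other primes is that of $U$ or $\widetilde U$. The spherical Hecke algebras act locally finitely, so passing to a generalized eigenspace is exact.

By the Hochschild--Serre spectral sequence for $U_p$, there is $b$ with $e_\omega\cH^b(Y)_\fm\ne0$. Let $\Pi$ be the image of $\cH^b_c(Y)_\fm$ in $\cH^b(Y)_\fm$. It is a smooth representation of $\bM(\Q_2\times\Q_p)$. By Lemma \ref{cusp} we have $e_\omega\Pi\ne0$.

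Let $\widetilde Y^{\bP}$ be the stratum of $\bP$ in the Borel--Serre boundary $\partial\widetilde Y$. It is open, so the natural map $\cH_c^b(\widetilde Y^{\bP})\to\cH^b(\widetilde Y^{\bP})$ factors through $\cH^b(\partial\widetilde Y)$. We recall its structure from \cite[\S5.2]{Sc} and \cite[\S3]{NT}. The stratum is induced from the locally symmetric space of $\bP$, which is a bundle of $4$-tori over $Y$. The cohomology of the fibres in positive degree vanishes in the limit over the levels at $p$. Hence the components of $\widetilde Y^{\bP}$ which belong to the trivial double coset away from $2p$ contribute direct summands
\[
\Ind_{\bP(\Q_2\times\Q_p)}^{\widetilde\bG(\Q_2\times\Q_p)}\cH_c^b(Y)\qquad\text{and}\qquad\Ind_{\bP(\Q_2\times\Q_p)}^{\widetilde\bG(\Q_2\times\Q_p)}\cH^b(Y)
\]
to $\cH_c^b(\widetilde Y^{\bP})$ and $\cH^b(\widetilde Y^{\bP})$. The algebra $\widetilde\bT$ acts on them through $\mathcal S$. Therefore the representation induced from $\Pi$ is a subquotient of $\cH^b(\partial\widetilde Y)$. We induce first at $p$ and then apply Lemma \ref{induct}. This shows that $\tilde\fm:=\fm\circ\mathcal S$ occurs in $\tilde e\,\cH^b(\partial\widetilde Y)$.

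By the long exact sequence of the boundary, $\tilde\fm$ occurs in $\tilde e\,\cH_c^{b+1}(\widetilde Y)$ or in $\tilde e\,\cH^b(\widetilde Y)$. In the second case it occurs at some finite level. By Poincar\'e duality and the invariance of $\tilde e$ under inversion, the dual system $\tilde\fm^\vee$ then occurs in $\tilde eH_c^{8-b}$ at that level. By Hochschild--Serre it occurs in $\tilde e\,\cH_c^*(\widetilde Y)$. So in both cases one of $\tilde\fm,\tilde\fm^\vee$ occurs in $\tilde e\,\cH_c^*(\widetilde Y)$. Call it $\tilde\fm'$.

Extend scalars to the integers of a sufficiently large finite extension of $\Q_p$, and consider the commutative algebra $\widetilde\bT[\tilde e]$. By (II), its character given by $\tilde\fm'$ and $\tilde e\mapsto1$ factors through its image in the endomorphisms of finitely many spaces of holomorphic cusp forms. The Hecke eigenvalues on these spaces are integral, so this image is finite and flat over $\Z_p$. Hence the character lifts to a system of eigenvalues of a cusp form. We obtain a cohomological cuspidal representation $\widetilde\Pi$, unramified outside $S$, with $\tilde e\widetilde\Pi_2\ne0$ and with eigenvalues congruent to $\tilde\fm'$.

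Thus $\widetilde\Pi_2$ lies in $\mathfrak s$. By (III), the semisimplified restriction of its Galois representation to inertia at $v$ is of the form $\phi_1'\oplus\phi_2'$. By (I) and the theorems of Chebotarev and Brauer--Nesbitt, the reduction of this Galois representation is $\bar r_\fm\oplus(\bar r_\fm^c)^\vee$ or its dual, up to cyclotomic twists of the summands. Such twists are unramified at $v$.
\end{proof}

\begin{prop}\label{image}
Let $\fm$ be as in Proposition \ref{lgc}. Then the image of $\bar r_\fm$ contains a conjugate of $\SL_2(\F_p)$, and $\varepsilon(\bar r_\fm)=(-1)^{k+k'}$.
\end{prop}

\begin{proof}
The images of the $\phi_i$ have order prime to $p$. So reduction preserves these images and the irreducibility of $\phi_1$ on inertia. By Proposition \ref{lgc}, at one of the places $v,\bar v$ the restriction of $\bar r_\fm$ to inertia is the reduction of $\phi_1$ or $\phi_1^\vee$. By Schur's lemma the same holds on the Weil group, up to an unramified twist. In particular $\bar r_\fm$ is irreducible, and its projective image contains $A_4$. At the other place, the semisimplified restriction to inertia is the reduction of $\phi_2$ or $\phi_2^\vee$. So the projective image contains an element of order greater than $5$.

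By Dickson's theorem, an irreducible finite subgroup of $\PGL_2(\Fb)$ is dihedral, or isomorphic to $A_4$, $S_4$ or $A_5$, or contains a conjugate of $\PSL_2(\F_p)$. Only the last case is possible here. As $p\ge5$, the first claim follows by taking commutators.

We regard the coefficient system as defined by the action of $U_p$ on $V_{k,k'}\otimes\Fb$. The centre $\A_{F,f}^\times$ acts on the cohomology through a ray class group, which is generated by the operators $S_w$ with $w$ outside $S$. So it acts on an eigenclass for $\fm$ by a character $\psi$. By (I), the character $\det\bar r_\fm$ corresponds to the product of $\psi$ and a power of the cyclotomic character. Consider the idele which is $-1$ above $p$ and $1$ elsewhere. It lies in $U_p$ and acts on $V_{k,k'}$ by $(-1)^{k+k'}$, so this is the value of $\psi$ on it. The value of the cyclotomic character on it is $N_{F/\Q}(-1)=1$.
\end{proof}

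\section{Proof of the main results}\label{secproof}

\begin{proof}[Proof of Theorem \ref{theo1}]
By Lemma \ref{height} and Proposition \ref{exact}, the torsions $t(m)$ satisfy the hypotheses of Proposition \ref{rank}. Let $\cP=\bigcup_{m\in\cM}\cP(m)$. By Lemma \ref{height}(1), the $t(m)$ with $m\in\cM$ are units at all primes of $F$ not above $\cP$ or $N_0$. So they generate a group of rank at most $[F:\Q]\,\#\cP+O(1)$. Proposition \ref{rank}, with $2[F:\Q]A$ in place of $A$, gives the first statement.

For $A>0$ let $\cM_A$ be the set of all $m$ such that $\cP(m)$ contains no prime greater than $Am$. For large $B$, the union of the $\cP(m)$ with $m\in\cM_A$ and $m\le B$ has at most $2AB/\log B$ elements, by the prime number theorem. By the first statement, $\cM_A$ has density zero.

Choose $B_1<B_2<\cdots$ such that $\#(\cM_j\cap[1,B])\le B/j$ for all $B\ge B_j$. The sets $\cM_j$ increase with $j$, so the set $\bigcup_j\bigl(\cM_j\cap[B_j,B_{j+1})\bigr)$ has density zero. On its complement \eqref{erdos} holds.
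\end{proof}

\begin{proof}[Proof of Theorem \ref{theo2}]
Let $\Gamma$, $U$ and $W$ be as in section \ref{secgal}. We have $n=1$ and $\bG=\SL_2\times\SL_2$. We embed $\Gamma$ into $\bG(\cO)$ by $\gamma\mapsto(\gamma,\bar\gamma)$ and take $R=\cO$. With $\tau_1=k'+\frac12$ and $\tau_2=\frac12$ we can take $V(m)=V_{k,k'}$, where $k=k'+1+2m$.

By Lemma \ref{cusp}, Theorem \ref{theo1} applies. So for $m$ in a set of density one there is $p\in\cP(m)$ with $p/k\to\infty$, and we may assume that $p\nmid N_1$. By the universal coefficient theorem, $H^*(\Gamma,L(m)\otimes_\cO\Fb)\neq0$ for some homomorphism $\cO\to\Fb$. The module $W\otimes_\Z\Fb$ is the direct sum of the reductions of $\omega^\vee$ under the homomorphisms $\cO_E\to\Fb$, and each of these extends to $\Lambda$. Hence, for a suitable $\Lambda\to\Fb$,
\[
H^*(\Gamma,V_{k,k'}\otimes\omega^\vee\otimes\Fb)\ne0 .
\]
The group $\Gamma$ has cohomological dimension $2$ and Euler characteristic $0$. So the cohomology is nonzero in degree one.

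Since $\Gamma\bs\bH^3$ is a component of $Y_{U^0}$ and $p$ does not divide the degree of $Y_U\to Y_{U^0}$, it follows that $e_\omega H^1(Y_U,V_{k,k'}\otimes\Fb)\ne0$. Choose a Hecke eigenclass in this space. Its Galois representation has property (1) by (I), and properties (2) and (3) by Proposition \ref{image}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{kor1}]
Take the representations of Theorem \ref{theo2}. Their characteristics tend to infinity. Twisting multiplies the determinant by a square, so it does not change $\varepsilon$. It remains to show that $\varepsilon=1$ in each of the three cases.

In case (1), the determinant of the lift is a character which is crystalline above $p$. It therefore corresponds to an algebraic Hecke character which is unramified above $p$. On $(\cO\otimes\Z_p)^\times$ it is given by $z\mapsto z^\alpha\bar z^\beta$, where $(\alpha,\beta)$ is the infinity type up to sign. Purity of weight $\mathsf w$ gives $\alpha+\beta=\pm2\mathsf w$. So its value at $-1$ is $1$.

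In case (2), the determinant is the reduction of the character attached to a twist of the central character by a power of the norm. This Hecke character is algebraic and unramified above $p$. By Clozel's purity lemma \cite[Lemme 4.9]{Cl}, its infinity type again satisfies $\alpha+\beta\in2\Z$.

In case (3), the determinant, as a character of the ideles, factors through the norm to $\Q$, and $N_{F/\Q}(-1)=1$.
\end{proof}

\end{document}
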